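\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\BA}{{\mathbb A}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CU}{{\mathcal U}}
\newcommand{\CY}{{\mathcal Y}}
\newcommand{\Fg}{{\mathfrak g}}
\newcommand{\Fh}{{\mathfrak h}}
\newcommand{\Fl}{{\mathfrak l}}
\newcommand{\Fm}{{\mathfrak m}}
\newcommand{\Fp}{{\mathfrak p}}
\newcommand{\To}{\longrightarrow}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Mat}{\operatorname{Mat}}
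\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Un}{\operatorname{U}}
\newcommand{\SU}{\operatorname{SU}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\numberwithin{equation}{section}

\begin{document}

\title[Superlinear growth]%
      {Superlinear growth in the theorems\\ of de Franchis and Faltings}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We consider a fixed curve $C$ of genus at least two and ask how many
  morphisms it can receive from a curve of genus~$g$, and how many points
  it can have over a number field of degree~$d$.

  For $C : y^2 = x^6 + 1$, we obtain $\gg g^{4/3}$ morphisms and $\gg d^3$
  points. The examples known so far for de~Franchis' theorem with fixed
  target were linear in~$g$. The number of points is also at least cubic in
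  the Mordell-Weil rank, which rules out the linear Mordell-Lang bound
  that Stoll asked about.

  The proof maps a three-dimensional ball quotient of congruence level
  onto~$C$ and restricts this map to Hecke translates of a modular curve
  and of a CM point.
\end{abstract}

\maketitle


\section{Introduction}

Let $C$ be a smooth projective curve of genus at least~$2$ over a number
field, and let $J$ be its Jacobian. By Faltings' theorem, $C(K)$ is finite
for every number field~$K$. By the theorem of de~Franchis, the set
$\Mor(X,C)$ of nonconstant morphisms $X \to C$ is finite for every smooth
projective complex curve~$X$. Suppose that $C$ stays fixed while $K$ or~$X$
varies. How fast can the size of these sets grow with the genus of~$X$,
the degree of~$K$, or the rank of~$J(K)$?

Linear growth is easy to achieve, using unramified Galois covers of~$C$,
Galois conjugates of a point, or independent points, respectively. There
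are also reasons to suspect that one cannot do better. Stoll~\cite{Stoll06}
proved that rational points on twists tend to be independent. For instance,
among the quadratic twists of a hyperelliptic curve whose rank~$r$ is less
than the genus, all but finitely many have at most $2r$ rational
non-Weierstrass points. The dimension count behind the Zilber-Pink
conjecture suggests a linear bound in every rank, apart from points that
occur systematically in families; see \cite{Stoll19}, \S~2.

We will show that all three growth rates can be superlinear, by a power.
For the rest of the paper, $C$ is the curve of genus~$2$ given by
\[ C : y^2 = x^6 + 1 \,. \]
Our first result concerns morphisms.

\begin{Theorem} \label{IntroThmMaps}
  There is a constant $c > 0$ such that for every sufficiently large~$g$,
  some smooth projective complex curve $X$ of genus~$g$ satisfies
  \[ \#\Mor(X, C) \ge c\,g^{4/3} \,. \]
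  For infinitely many~$g$, one can take $X$ to be a modular curve~$X(n)$.
\end{Theorem}

When the target is allowed to vary, Kani~\cite{Kani} showed that there is no
polynomial bound in~$g$. For a fixed target, Chen and
Salter~\cite{ChenSalter} record that the largest known examples are linear
in~$g$ and come from automorphisms. Since $\#\Aut(X) \le 84(g-1)$, our
morphisms form $\gg g^{1/3}$ orbits under $\Aut(X) \times \Aut(C)$. For upper
bounds, which are far larger, see \cite{Tanabe99}, \cite{Chamizo}
and~\cite{Tanabe26}.

Over number fields the exponent is bigger.

\begin{Theorem} \label{IntroThmTower}
  For all but finitely many primes $p \equiv 1 \bmod 3$, there are a number
  field~$K$, a $\Z_p$-extension of~$K$ with layers~$K_n$, and constants
  $c, c' > 0$ such that for all $n \ge 0$,
  \[ \#C(K_n) \ge c\,[K_n : \Q]^3 \qquad\text{and}\qquad
     \rank J(K_n) \le c'\,[K_n : \Q] \,. \]
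\end{Theorem}

The tower is obtained from the anticyclotomic $\Z_p$-extension
of~$\Q(\sqrt{-3})$. In such a tower, the Heegner points of $p$-power
conductor on a modular curve give only linear growth. By the work of
Caporaso, Harris and Mazur~\cite{CHM} and Pacelli~\cite{Pacelli}, Lang's
conjecture yields a bound $B(g,d)$ for the number of points on curves of
genus~$g$ over fields of degree at most~$d$. Thm.~\ref{IntroThmTower} shows
that any such bound has $B(2,d) \gg d^3$.

Eliminating the degree, we find that points on~$C$ can be very far from
independent.

\begin{Theorem} \label{IntroThmRank}
  There is a constant $c > 0$ such that for every sufficiently large~$r$,
  some number field~$K$ satisfies $\rank J(K) \le r$ and
  $\#C(K) \ge c\,r^3$.
\end{Theorem}

Let $N(g,r)$ be the largest number of points that a complex curve of
genus~$g$ can have in a subgroup of rank~$r$ of its Jacobian. By Dimitrov,
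Gao and Habegger~\cite{DGH} and K\"uhne~\cite{Kuehne}, we have
$N(g,r) \le c(g)^{r+1}$. At the end of \S~2 of~\cite{Stoll19}, Stoll asks
whether $N(g,r) \ll g + r$. The answer is no, since $N(2,r) \gg r^3$.

All our results are lower bounds. We do not decide whether polynomial upper
bounds hold. Nor do we address the variant of Stoll's question in which the
degree of the number field is fixed.

The idea of the proof is as follows. We find a Shimura variety~$W$, attached
to a unitary group of signature~$(3,1)$, and a nonconstant morphism
$F : W \to C$. At a split prime~$p$, the unitary group is~$\GL_4(\Q_p)$. We
translate a Shimura subvariety for $\Un(m-1,1)$ by unipotent block matrices
whose off-diagonal block has size $m \times (4-m)$ and denominator~$p^k$.
There are $p^{m(4-m)k}$ translates, and a single level structure of
level~$p^k$ on the subvariety serves for all of them. For $m = 2$, this gives
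$p^{4k}$ maps from one modular curve of genus $\ll p^{3k}$. For $m = 1$, it
gives $p^{3k}$ points over one field of degree $\ll p^k$. The Andr\'e-Oort
theorem then shows that a positive proportion remain distinct after
applying~$F$.

Two features of~$W$ matter. It must have dimension at least three, since a
surface would give only $p^{2k}$ maps. It must also have {\em congruence}
level, since otherwise each translate could require its own covering of the
modular curve.

The map~$F$ comes from forgetting two points in a moduli space of Deligne and
Mostow. Such forgetful maps were classified by Deraux~\cite{Deraux}, who found
in this way a three-dimensional ball quotient mapping onto a curve. What we
have to add is that, in our example, the covering needed to reach~$C$ is
given by congruence conditions. The idea of separating Hecke translates of CM
points by means of Andr\'e-Oort is due to Cornut~\cite{Cornut}, in the
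setting of Heegner points.

We construct~$F$ in section~\ref{SectGeom}. The following two sections
contain the main theorem and its applications. The last two sections supply
the input from Andr\'e-Oort and the proof of the main theorem.


\section{Notation}

We set $\omega = e^{2\pi i/3}$, $E = \Q(\omega) \subset \C$,
$\CO = \Z[\omega]$ and $\theta = \sqrt{-3}$. Thus $\CO/2\CO = \F_4$ and
$\CO/\theta\CO = \F_3$. The ring class field of~$E$ of conductor~$n$
is~$H_n$, and $\BA_f$ is the ring of finite ad\`eles of~$\Q$.

Let $V$ be an $E$-vector space with a hermitian form~$h$ of signature~$(3,1)$;
we abbreviate $h(v,v)$ to~$h(v)$. We regard $\Un(V)$ and $\SU(V)$ as algebraic
groups over~$\Q$. The negative lines in $V \otimes_E \C$ form a complex
ball~$\BB$ of dimension~$3$. A point of~$\BB$ is called an {\em $E$-line} if
it is spanned by a vector in~$V$. The $E$-lines are dense in~$\BB$, and
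likewise in any sub-ball defined by a subspace of~$V$.


\section{Some Geometry} \label{SectGeom}

We work with six points on the line, carrying the weights
$\mu = \frac{1}{6}(3,3,2,2,1,1)$. The numbers $t_j = e^{2\pi i \mu_j}$ are
\[ (t_1, \dots, t_6) = (-1, -1, \omega, \omega, -\omega^2, -\omega^2) \,. \]
Let $\Sigma = \langle (12), (34), (56) \rangle$, and let $\CY$ be the quotient
by~$\Sigma$ of the space of tuples $(x_1, \dots, x_6)$ of distinct complex
numbers. Its fundamental group~$\Br$ consists of the braids on six strands
whose permutation lies in~$\Sigma$. We can view~$\CY$ as the space of triples
of monic quadratic polynomials, with three discriminant and three resultant
hypersurfaces removed. So the abelianization of~$\Br$ is generated by six
meridians: the half twists $\tau_{12}, \tau_{34}, \tau_{56}$ and the full
twists $\tau_{13}, \tau_{15}, \tau_{35}$ of the indicated strands.

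Let $\Pi = \langle a_1, \dots, a_6 \mid a_1 \cdots a_6 = 1 \rangle$, and
define $\chi : \Pi \to \CO^\times$ by $\chi(a_j) = t_j$. The standard braid
generator~$\sigma_i$ acts on~$\Pi$ by $a_i \mapsto a_i a_{i+1} a_i^{-1}$ and
$a_{i+1} \mapsto a_i$. The group~$\Br$ preserves~$\chi$, so it acts by
pull-back on $\Lambda = H^1(\Pi, \CO_\chi)$. Writing $c_j = c(a_j)$ for a
cocycle~$c$, we have
\begin{equation} \label{EqnLambda}
  \Lambda = \Bigl\{ c \in \CO^6 \Bigm|
                    \sum_{j} t_1 \cdots t_{j-1}\,c_j = 0 \Bigr\}
            \Big/ \CO \cdot (t_1 - 1, \dots, t_6 - 1) \,.
\end{equation}
Since $t_5 - 1$ is a unit, $\Lambda$ is free of rank~$4$, and this description
remains valid modulo any prime of~$\CO$. Pull-back by~$\sigma_i$ is given by
\begin{equation} \label{EqnSigma}
  (c_i, c_{i+1}) \longmapsto \bigl((1 - t_{i+1})\,c_i + t_i\,c_{i+1},\; c_i\bigr)\,,
\end{equation}
with the other coordinates unchanged and with $t_i$ and $t_{i+1}$
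interchanged.

Put $V = \Lambda \otimes_\CO E$. Let $\CM$ be the quotient by~$\Sigma$ of the
dense open subset of~$M_{0,6}$ on which $\Sigma$ acts freely. We need the
following known facts. (Depending on conventions, $\chi$ may have to be
replaced by~$\bar\chi$. This has no effect on the arguments below.)

\begin{Theorem} \label{ThmDM}
  The space $V$ carries a $\Br$-invariant hermitian form~$h$ of
  signature~$(3,1)$. Let $\Gamma_\mu$ be the image of~$\Br$ in~$\Aut(\BB)$.
  \begin{enumerate}
    \item The period map is a multivalued local isomorphism from~$\CM$
          to~$\BB$, whose monodromy is given by the action of~$\Br$. It
          identifies $\CM$ with a Zariski open subset of the
          quasi-projective variety $\Gamma_\mu \backslash \BB$.
    \item There is an integer~$N_0 \ge 1$ such that $\Gamma_\mu$ contains the
          image of every unitary automorphism of~$\Lambda$ that is the
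          identity modulo~$N_0$.
  \end{enumerate}
\end{Theorem}
\begin{proof}
  The form~$h$ and part~(1) are due to Deligne and Mostow
  \cite{DM},~\cite{Mostow}; see also~\cite{Thurston}. Mostow's
  half-integrality condition holds: when $\mu_i + \mu_j < 1$, the number
  $(1 - \mu_i - \mu_j)^{-1}$ is $2$, $3$ or~$6$, except that it is~$3/2$ for
  the pair of equal weights $\mu_5, \mu_6$.

  Part~(2) follows from \cite{Doran}, Theorems 4 and~5. We recall the reason.
  The moduli space of stable divisors of degree~$12$ on~$\BP^1$ is the
  quotient of the $9$-ball by the {\em full} unitary group of a hermitian
  $\CO$-lattice~$\Lambda'$ of rank~$10$ (\cite{Thurston}, \cite{Allcock}).
  Collision of points embeds $V$ in $\Lambda' \otimes_\CO E$, and the period
  point of $(x_1, \dots, x_6)$ goes to that of the divisor
  \[ 3(x_1) + 3(x_2) + 2(x_3) + 2(x_4) + (x_5) + (x_6) \,. \]
  If $\gamma$ is the identity modulo a sufficiently divisible~$N_0$, then its
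  extension by the identity on~$V^\perp$ preserves~$\Lambda'$. The divisor
  above determines the point of~$\CM$. Hence $\gamma w \in \Gamma_\mu w$ for
  all~$w$ in a dense open subset of~$\BB$. As $\Gamma_\mu$ is countable,
  $\gamma$ acts as an element of~$\Gamma_\mu$.
\end{proof}

Consider the functions
\[ u = \frac{(x_1 - x_3)(x_2 - x_4)}{(x_1 - x_2)(x_3 - x_4)} \]
and
\[ z = 4u(u-1)
     = \frac{4(x_1 - x_3)(x_1 - x_4)(x_2 - x_3)(x_2 - x_4)}
            {(x_1 - x_2)^2 (x_3 - x_4)^2} \,. \]
Since $u$ is a cross-ratio and $z$ is $\Sigma$-invariant, $z$ is a nowhere
vanishing function on both $\CY$ and~$\CM$. Let $\psi(b) \in \Z$ be its
winding number along $b \in \Br$. The next result is the key to the
construction.

\begin{Proposition} \label{PropCongruence}
  Suppose that $b \in \Br$ acts as a scalar on $\Lambda/2\Lambda$ and on
  $\Lambda/\theta\Lambda$. Then the permutation of~$b$ fixes $1, 2, 3, 4$,
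  and $\psi(b)$ is divisible by~$6$.
\end{Proposition}
\begin{proof}
  Let $\Br_0$ be the subgroup of braids satisfying the hypothesis. We will
  construct six characters of~$\Br$ that vanish on~$\Br_0$.

  The map~\eqref{EqnSigma} has determinant~$-t_i$. Elements of~$\Br$ fix the
  linear form and the vector that appear in~\eqref{EqnLambda}. So the
  determinant of~$\tau_{ij}$ on~$\Lambda$ is $-t_i$ for a half twist and
  $t_i t_j$ for a full twist.

  Let $\Fl$ be $2\CO$ or~$\theta\CO$, and let
  $I = \{j \mid t_j \equiv 1 \bmod \Fl\}$. Then $I = \{1,2\}$ in the first
  case and $I = \{3,4\}$ in the second. The map $c \mapsto (c_j)_{j \in I}$
  gives an exact sequence of $\Br$-modules
  \[ 0 \To S_\Fl \To \Lambda/\Fl\Lambda \To (\CO/\Fl)^I \To 0 \,. \]
  For $j \in I$ and $a \in \Pi$, we have
  $c(a a_j a^{-1}) \equiv \chi(a)\,c_j \bmod \Fl$. Therefore a braid acts on
  the quotient by a monomial matrix, whose underlying permutation is the one
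  the braid induces on~$I$. It follows that the characters
  $\epsilon_1, \epsilon_2 : \Br \to \Z/2$ recording the permutations of
  $\{1,2\}$ and of $\{3,4\}$ vanish on~$\Br_0$. This proves the first claim.

  The two-dimensional space~$S_\Fl$ is the module~\eqref{EqnLambda} formed
  over~$\CO/\Fl$ with the four indices outside~$I$. A braid acts on it through
  the braid obtained by deleting the strands in~$I$. In particular, the
  formulas for the determinant apply to~$S_\Fl$ as well.

  {\em Reduction modulo~$\theta$.} The determinant on $\Lambda/\theta\Lambda$
  is a character $\epsilon_3$ with values in $\F_3^\times \cong \Z/2$. It is
  trivial on scalars. On the four strands defining~$S_\theta$, all $t_j$ are
  congruent to~$-1$, so the whole braid group on these strands acts, with
  image in~$\SL_2(\F_3)$. By~\eqref{EqnSigma}, its first generator acts as
  $c \mapsto c + (c_1 - c_2)(1,1,0,0)$, which has order~$3$ on~$S_\theta$.
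  There is a surjection $\SL_2(\F_3) \to \Z/3$ whose kernel has order~$8$ and
  contains the scalars. Its pull-back to the braid group is nontrivial, so up
  to sign it is the exponent sum modulo~$3$. Let $\delta_1(b) \in \Z/3$ be the
  exponent sum of~$b$ with strands $3$ and~$4$ deleted. We have shown that
  $\delta_1$ vanishes on~$\Br_0$.

  {\em Reduction modulo~$2$.} Define $\delta_2 : \Br \to \Z/3$ by
  \[ \omega^{\delta_2(b)}
       = \det(b \mid \Lambda/2\Lambda)\,\det(b \mid S_2) \in \F_4^\times \,. \]
  A scalar~$\lambda$ gives $\lambda^6 = 1$, so $\delta_2$ vanishes
  on~$\Br_0$. Next,
  \[ S_2 = \{ (c_3, c_4, c_5, c_6) \mid
              c_3 + \omega c_4 + \omega^2 c_5 + \omega c_6 = 0 \}
           \big/ \F_4 \cdot (\omega^2, \omega^2, \omega, \omega) \]
  has coordinates $\xi = c_3 + c_4$ and $\eta = c_5 + c_6$. The braids on these
  four strands that preserve $\{3,4\}$ are generated by $\sigma_3$,
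  $\sigma_5$ and~$\sigma_4^2$. The first two send $(\xi, \eta)$ to
  $(\omega\xi, \eta)$ and $(\xi, \omega^2\eta)$. The third conjugates $a_4$
  and~$a_5$ by $a = a_4 a_5$. We have $\chi(a) \equiv 1$ and
  $c(a) = c_4 + \omega c_5 = \omega\xi + \omega^2\eta$, so $\sigma_4^2$ acts by
  \[ (\xi, \eta) \longmapsto
       \bigl(\xi + (1 - \omega)\,c(a),\; \eta + (1 - \omega^2)\,c(a)\bigr)
       = (\omega\eta, \omega^2\xi) \,. \]
  Hence $\Br$ acts on~$S_2$ by monomial matrices. The underlying permutation
  is a character $\epsilon_4 : \Br \to \Z/2$ that vanishes on~$\Br_0$.

  The values of these characters and of~$\psi$ on the meridians are as
  follows.
  \[ \begin{array}{c|rrrrrr}
        & \tau_{12} & \tau_{34} & \tau_{56} & \tau_{13} & \tau_{15} & \tau_{35} \\
       \hline
       \epsilon_1 & 1 & 0 & 0 & 0 & 0 & 0 \\
       \epsilon_2 & 0 & 1 & 0 & 0 & 0 & 0 \\
       \epsilon_3 & 0 & 1 & 0 & 1 & 0 & 1 \\
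       \epsilon_4 & 0 & 0 & 0 & 0 & 0 & 1 \\
       \hline
       \delta_1   & 1 & 0 & 1 & 0 & 2 & 0 \\
       \delta_2   & 0 & 2 & 1 & 1 & 2 & 0 \\
       \hline
       \psi       & -1 & -1 & 0 & 1 & 0 & 0
     \end{array} \]
  Thus $\psi \equiv \epsilon_1 + \epsilon_3 + \epsilon_4 \bmod 2$ and
  $\psi \equiv \delta_2 - \delta_1 \bmod 3$, which gives the second claim.
\end{proof}

As an indefinite rational quadratic form in eight variables, $h$ is isotropic.
So we can fix an orthogonal basis $e_1, \dots, e_4$ of~$V$ such that all
$h(e_i)$ are integers and $h(e_1) = -h(e_2) < 0$. Let
$L = \bigoplus \CO e_i$, and let $\Gamma(n)$ be the group of unitary
automorphisms of~$L$ that are the identity modulo~$n$. We fix a multiple~$N$
of~$6$ so divisible that $\Gamma = \Gamma(N)$ preserves~$\Lambda$ and acts
trivially on $\Lambda/6N_0\Lambda$. The group~$\Gamma$ is torsion-free and
therefore acts freely on~$\BB$. The quotient
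\[ W = \Gamma \backslash \BB \]
is a smooth quasi-projective threefold.

\begin{Theorem} \label{ThmPencil}
  There is a nonconstant morphism $F : W \To C$.
\end{Theorem}
\begin{proof}
  By Thm.~\ref{ThmDM}, there is a finite morphism
  $W \to \Gamma_\mu \backslash \BB$, and the preimage~$W^\circ$ of~$\CM$ is a
  connected unramified covering of~$\CM$. Take a loop in~$W^\circ$. Its image
  in~$\CM$ lifts to a loop~$b$ in~$\CY$, because the part of~$\CY$
  above~$\CM$ maps onto~$\CM$ by a submersion with connected fibers (they are
  Zariski open in~$\PGL_2(\C)$).

  The braid~$b$ acts on~$\BB$ like some $\gamma \in \Gamma$, so it acts on~$V$
  as $\lambda\gamma$ with $\lambda \in E^\times$. Both $b$ and~$\gamma$
  preserve~$\Lambda$, so $\lambda$ is a unit, and Prop.~\ref{PropCongruence}
  applies to~$b$. Hence $u$ and $z^{1/6}$ return to their initial values along
  the loop. This shows that
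  \[ x = z^{1/6} \qquad\text{and}\qquad y = 2u - 1 \]
  are single-valued on~$W^\circ$. They are holomorphic sections of finite
  \'etale coverings of~$W^\circ$ and so are regular functions. Since
  $y^2 = z + 1 = x^6 + 1$, they define a nonconstant morphism
  $W^\circ \to C$. It extends to~$W$, because $W$ is smooth and $C$ is a
  closed subvariety of an abelian variety.
\end{proof}


\section{The main result --- analytic version} \label{SectAnalytic}

Let $\CU \subset \Un(V)(\BA_f)$ be the group of elements that preserve
$\hat{L} = L \otimes \hat{\Z}$ and are the identity modulo~$N$. Then
$\Gamma = \Un(V)(\Q) \cap \CU$.

Fix a prime $p \equiv 1 \bmod 3$ that divides neither~$N$ nor any~$h(e_i)$,
and write $p\CO = \Fp\bar\Fp$. We have
$V \otimes \Q_p = V_\Fp \oplus V_{\bar\Fp}$, and $h$ puts the two summands in
duality. The action on $V_\Fp = \bigoplus \Q_p e_i$ identifies $\Un(V)(\Q_p)$
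with $\GL_4(\Q_p)$, and the $p$-component of~$\CU$ with $\GL_4(\Z_p)$.

For $m \in \{1, 2\}$, let $V_m$ be the span of $e_1, \dots, e_m$, and let
$\BB_m \subset \BB$ be the set of negative lines in $V_m \otimes_E \C$. So
$\BB_1$ is a single point~$w_1$, and $\BB_2$ is a disc. The orthogonal
complement~$V_m^\perp$ is positive definite.

For $k \ge 0$, let $\CA_{m,k}$ be a set of representatives of
\[ p^{-k} \Mat_{m \times (4-m)}(\Z_p) \big/ \Mat_{m \times (4-m)}(\Z_p) \,; \]
it has $p^{m(4-m)k}$ elements. For $A \in \CA_{m,k}$, set
\[ \nu_A = \begin{pmatrix} 1_m & A \\ 0 & 1_{4-m} \end{pmatrix}
     \in \SU(V)(\Q_p) \subset \SU(V)(\BA_f) \,. \]
The group $\SU(V)$ is simple, simply connected and noncompact at infinity. By
strong approximation, there is $\alpha_A \in \SU(V)(\Q)$ such that
\begin{equation} \label{EqnApprox}
  \alpha_A \nu_A \in \CU \,.
\end{equation}
We define the Hecke translate
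\[ j_A : \BB_m \To W \,, \qquad w \longmapsto \Gamma \alpha_A w \,. \]

\begin{Theorem} \label{ThmMain}
  There is a constant $c > 0$ such that the following holds for all
  sufficiently large~$k$.
  \begin{enumerate}
    \item The points $F(j_A(w_1))$ with $A \in \CA_{1,k}$ include at least
          $c\,p^{3k}$ distinct points of~$C$.
    \item The maps $F \circ j_A$ with $A \in \CA_{2,k}$ include at least
          $c\,p^{4k}$ distinct nonconstant maps $\BB_2 \to C$.
  \end{enumerate}
\end{Theorem}

We postpone the proof to section~\ref{SectProof}.


\section{The main result --- arithmetic version}

We now determine the fields of definition of these points and the levels of
these maps. Both come from one observation. Suppose that
$\delta \in \Un(V_m)(\BA_f)$, extended by the identity on~$V_m^\perp$,
preserves~$\hat{L}$ and is the identity modulo~$Np^k$. Then
\begin{equation} \label{EqnLevel}
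  \nu_A^{-1} \delta\,\nu_A \in \CU \qquad\text{for all $A \in \CA_{m,k}$.}
\end{equation}
Away from~$p$ there is nothing to check, and the component at~$p$ is
\[ \begin{pmatrix} \delta & (\delta - 1) A \\ 0 & 1 \end{pmatrix}
     \in \GL_4(\Z_p) \,. \]

\begin{Theorem} \label{ThmArith}
  There are a number field~$K'$, an integer $N_1 \ge 1$ and a constant
  $c > 0$ such that for all sufficiently large~$k$,
  \[ \#C(K' H_{Np^k}) \ge c\,p^{3k} \qquad\text{and}\qquad
     \#\Mor(X(N_1 p^k), C) \ge c\,p^{4k} \,. \]
\end{Theorem}
\begin{proof}
  The map $w \mapsto [w, 1]$ identifies $W$ with a connected component of the
  Shimura variety
  \[ \Un(V)(\Q) \backslash \bigl(\BB \times \Un(V)(\BA_f)\bigr) / \CU \,, \]
  which has a canonical model over~$E$; see \cite{GGP}, \S~27. The
  point~$w_1$ is special, with torus~$\Un(V_1)$, the norm one torus of~$E$.
  By the definition of canonical models (\cite{Milne}, \S~12), the points
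  $[w_1, \nu]$ are defined over the maximal abelian extension of~$E$, and the
  Artin symbol of a finite id\`ele~$s$ sends $[w_1, \nu]$ to
  $[w_1, \delta\nu]$. Here $\delta$ acts as $(s/\bar{s})^{\pm 1}$ on~$V_1$ and
  trivially on~$V_1^\perp$; the sign depends on conventions.

  The field $H_{Np^k}$ is the fixed field of the Artin symbols of the units~$s$
  of $\hat{\Z} + Np^k\hat{\CO}$. For these, $s/\bar{s} \equiv 1 \bmod Np^k$.
  So by \eqref{EqnApprox} and~\eqref{EqnLevel}, all the points
  \[ j_A(w_1) = [\alpha_A w_1, 1] = [w_1, \nu_A] \,, \qquad A \in \CA_{1,k} \,, \]
  are defined over~$H_{Np^k}$. Taking $k = 0$, we see that the component~$W$
  is defined over~$H_N$. There are only finitely many nonconstant morphisms
  $W \to C$, by~\cite{KO}, and $\Aut(\C/H_N)$ permutes them. Hence $F$ is
  defined over a finite extension~$K'$ of~$H_N$. The first inequality now
  follows from Thm.~\ref{ThmMain}~(1).

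  Since $V_2$ is a hyperbolic plane, a change of basis over~$E$ identifies
  $\SU(V_2)$ with $\SL_2$ over~$\Q$ and $\BB_2$ with the upper half plane.
  Clearing the denominators of this change of basis, we find~$N_1$ such that
  for all~$k$, the principal congruence subgroup of level~$N_1 p^k$
  in~$\SL_2(\Z)$ is carried into~$\Gamma(Np^k)$. If $\delta$ is in this
  subgroup, then \eqref{EqnApprox} and~\eqref{EqnLevel} give
  \[ \alpha_A \delta \alpha_A^{-1} \in \Un(V)(\Q) \cap \CU = \Gamma
     \qquad\text{for all $A \in \CA_{2,k}$.} \]
  So $F \circ j_A$ descends to a holomorphic map $Y(N_1 p^k) \to C$. As $C$ is
  compact of genus~$2$, this map extends over the cusps. The second
  inequality follows from Thm.~\ref{ThmMain}~(2).
\end{proof}

The theorems of the introduction are now easy to deduce. The genus of~$X(n)$
is at most~$n^3$ and tends to infinity with~$n$, so the curves~$X(N_1 p^k)$
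have the property required in Thm.~\ref{IntroThmMaps}. For an arbitrary
large~$g$, take $k$ maximal with $2(N_1 p^k)^3 \le g$. Then
$p^k \gg g^{1/3}$, and $X(N_1 p^k)$ has a ramified double cover~$X$ of genus
exactly~$g$. Composing with the covering map gives $\gg g^{4/3}$ distinct
morphisms $X \to C$.

For Thm.~\ref{IntroThmTower}, let $K$ be a number field containing
$K' H_{Np}$ over which all points of~$J[p]$ are rational. The fields
$H_{Np^{n+1}}$ are the layers of a $\Z_p$-extension of~$H_{Np}$, unramified
outside~$p$. Its compositum with~$K$ is a $\Z_p$-extension of~$K$, whose
$n$th layer~$K_n$ contains~$H_{Np^{n+1}}$. By Thm.~\ref{ThmArith},
$\#C(K_n) \gg p^{3n}$ for large~$n$. This extends to all~$n$, since $C(\Q)$
is not empty.

To bound the rank, let $\CG_n$ be the Galois group of the maximal pro-$p$
extension of~$K_n$ unramified outside~$6p$. The group~$\CG_0$ has a finite
number~$s$ of topological generators. Since $\CG_n$ is an open subgroup of
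index~$p^n$ in~$\CG_0$, it has at most $s p^n$ generators, by Schreier's
formula. The Jacobian has good reduction outside~$6$, so $p$-descent embeds
$J(K_n)/pJ(K_n)$ in $\Hom(\CG_n, J[p])$. Hence $\rank J(K_n) \le 4 s p^n$,
which completes the proof of Thm.~\ref{IntroThmTower}.

Finally, Thm.~\ref{IntroThmRank} follows by fixing one such tower and taking
$n$ maximal with $4 s p^n \le r$.


\section{The Andr\'e-Oort machine}

The fibers of~$F$ are surfaces, so a priori $F$ could identify a great many
of our points. In this section we show that this can only happen on finitely
many totally geodesic divisors.

We use the Andr\'e-Oort conjecture in the following form: {\em the Zariski
closure of any set of special points in~$W$, or in $W \times W$, is a finite
union of special subvarieties.} Both varieties are components of Shimura
varieties of PEL type, so this follows from Tsimerman's theorem for the moduli
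space of abelian varieties~\cite{Tsimerman}.

Call a point of~$W$ a {\em line point} if it is the image of an $E$-line.
Line points are special. For $0 \neq v \in L$, let $Z_v \subset W$ be the
image of $\{w \in \BB \mid w \perp v\}$. The preimage of~$Z_v$ in~$\BB$ is the
union of the hyperplanes $(\gamma v)^\perp$ for $\gamma \in \Gamma$. This
union is locally finite, since the vectors~$\gamma v$ lie in~$L$ and have the
same norm.

\begin{Lemma} \label{LemmaLinePoints}
  Let $W' \subsetneq W$ be Zariski closed. Then the line points in~$W'$ lie
  in a finite union of sets~$Z_v$.
\end{Lemma}
\begin{proof}
  By Andr\'e-Oort, we can assume that $W'$ is special. It is then the image
  of a totally geodesic complex submanifold of~$\BB$, that is, of the set of
  negative lines in a proper complex subspace $T \subset V \otimes_E \C$.
  Each line point in~$W'$ is the image of a line in $T \cap V$. This is a
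  proper $E$-subspace of~$V$, so it is orthogonal to some $0 \neq v \in L$.
\end{proof}

Now consider the Zariski closed set
\[ R = \{ (P, Q) \in W \times W \mid F(P) = F(Q) \} \,. \]

\begin{Lemma} \label{LemmaGoursat}
  Let $S \subset R$ be a special subvariety of $W \times W$ that dominates
  the first factor. Then $\dim S = 3$.
\end{Lemma}
\begin{proof}
  Let $\Fg = \mathfrak{su}(3,1)$; this is a simple real Lie algebra. The
  variety~$S$ is the image of a totally geodesic submanifold
  $D \subset \BB \times \BB$, which is the symmetric space of a semisimple
  subalgebra $\Fh \subset \Fg \oplus \Fg$. Choose $(w, w') \in D$. Then
  $D = \exp(\Fm) \cdot (w, w')$, where $\Fm \subset \Fh$ is the
  $(-1)$-eigenspace of the Cartan involution at~$(w, w')$.

  Since $S$ dominates the first factor, countably many translates of the
  first projection of~$D$ cover an open subset of~$\BB$. So $\Fm$ projects
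  onto the whole $(-1)$-eigenspace in~$\Fg$, which generates~$\Fg$. Thus the
  first projection $\Fh \to \Fg$ is surjective. Write
  $\Fh = \Fh_1 \oplus \Fh_2$ as a sum of ideals, where $\Fh_2$ is its kernel
  and $\Fh_1 \cong \Fg$.

  On~$\Fh_1$, the second projection is zero or an isomorphism. If it is zero,
  then $D$ contains $\BB \times \{w'\}$, and $F$ is constant, a contradiction.
  So it is an isomorphism. The second projection of~$\Fh_2$ then centralizes
  all of~$\Fg$, whence $\Fh_2 = 0$. Therefore $\Fh \cong \Fg$, and $D$ has the
  same dimension as~$\BB$.
\end{proof}

\begin{Proposition} \label{PropFibers}
  There are an integer $M \ge 1$ and a finite union
  $Z = Z_{v_1} \cup \dots \cup Z_{v_l}$ with the following property. For
  every line point $P \notin Z$, at most $M$ line points~$Q$ satisfy
  $F(Q) = F(P)$.
\end{Proposition}
\begin{proof}
  By Andr\'e-Oort, the pairs of line points in~$R$ lie in finitely many
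  special subvarieties $S_i \subset R$. By Lemma~\ref{LemmaGoursat}, each first
  projection $S_i \to W$ is either not dominant or generically finite. So
  there are $M$ and a Zariski closed $W' \subsetneq W$ such that
  $\bigcup S_i$ has at most $M$ points above any $P \notin W'$. Now apply
  Lemma~\ref{LemmaLinePoints} to~$W'$.
\end{proof}


\section{Proof of the main result} \label{SectProof}

We return to the setting of section~\ref{SectAnalytic} and treat the cases
$m = 1$ and $m = 2$ together. In order to apply Prop.~\ref{PropFibers}, we
need to know that the translates~$j_A$ are distinct and that few of them land
in~$Z$.

\begin{Lemma} \label{LemmaDistinct}
  The maps $j_A : \BB_m \to W$ with $A \in \CA_{m,k}$ are pairwise distinct.
\end{Lemma}
\begin{proof}
  Suppose that $j_A = j_{A'}$. Since $\Gamma$ is countable, there is a single
  $\gamma \in \Gamma$ such that $\zeta = \alpha_{A'}^{-1} \gamma \alpha_A$
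  fixes~$\BB_m$ pointwise. Then $\zeta$ preserves $V_m$ and~$V_m^\perp$; let
  $\zeta_1$ and~$\zeta_2$ be its two diagonal blocks. By~\eqref{EqnApprox},
  $\nu_{A'}^{-1} \zeta \nu_A \in \CU$. Away from~$p$, this element
  is~$\zeta$. At~$p$, we find
  \[ \begin{pmatrix} \zeta_1 & \zeta_1 A - A' \zeta_2 \\ 0 & \zeta_2 \end{pmatrix}
       \in \GL_4(\Z_p) \,, \]
  so $\zeta \in \GL_4(\Z_p)$ as well. Hence $\zeta \in \Gamma$. As $\Gamma$
  acts freely on~$\BB$, we get $\zeta = 1$. The upper right block now shows
  that $A - A'$ is integral, so $A = A'$.
\end{proof}

\begin{Lemma} \label{LemmaFewBad}
  As $k \to \infty$, the number of $A \in \CA_{m,k}$ with
  $j_A(\BB_m) \subset Z$ is $O(p^{m(3-m)k})$.
\end{Lemma}
\begin{proof}
  For such an~$A$, there are $i$ and $\gamma \in \Gamma$ with
  $\alpha_A \BB_m \subset (\gamma v_i)^\perp$, again by countability. So
  \[ v = \alpha_A^{-1} \gamma v_i \]
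  is a nonzero vector in~$V_m^\perp$ with $h(v) = h(v_i)$.
  By~\eqref{EqnApprox}, $\nu_A^{-1} v \in \hat{L}$.

  We claim that $v \in L$. It is clearly integral away from~$p$. At~$\Fp$, we
  regard $v$ as a column vector of length $4-m$. Then $\nu_A^{-1} v = (-Av, v)$,
  so $v$ is $\Fp$-integral, and
  \begin{equation} \label{EqnAv}
    A v \in \Z_p^m \,.
  \end{equation}
  Finally, $\nu_A$ acts trivially on $V_\Fp / (V_m)_\Fp$, and hence on the dual
  space $(V_m^\perp)_{\bar\Fp}$. So $v$ is also $\bar\Fp$-integral. This proves
  the claim.

  The lattice $L \cap V_m^\perp$ is positive definite, so $v$ belongs to a
  finite set that does not depend on~$k$. For a fixed $v \neq 0$,
  condition~\eqref{EqnAv} leaves $O(p^{(3-m)k})$ possibilities for each of the
  $m$ rows of~$A$.
\end{proof}

We can now prove Thm.~\ref{ThmMain}. Call $A \in \CA_{m,k}$ {\em good} if
$j_A(\BB_m) \not\subset Z$. By Lemma~\ref{LemmaFewBad}, at least half of
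all~$A$ are good when $k$ is large.

Let $A$ be good. We can choose an $E$-line $w \in \BB_m$ such that
$j_A(w) \notin Z$ and such that the points $j_{A'}(w)$, for
$A' \in \CA_{m,k}$, are pairwise distinct. For $m = 1$, the point $w = w_1$
works, by Lemma~\ref{LemmaDistinct}. For $m = 2$, the same lemma and the
goodness of~$A$ show that these conditions exclude only a closed discrete
subset of the disc, in which the $E$-lines are dense.

All the points~$j_{A'}(w)$ are line points. By Prop.~\ref{PropFibers}, at
most~$M$ of them have the same image under~$F$ as~$j_A(w)$. So
$F \circ j_{A'} = F \circ j_A$ holds for at most $M$ matrices~$A'$. The good
matrices therefore give at least
\[ \frac{1}{2M}\,p^{m(4-m)k} \]
distinct maps $\BB_m \to C$. For $m = 1$, this is part~(1) of the theorem.

For $m = 2$, it remains to see that $F \circ j_A$ is nonconstant when $A$ is
good. The map~$j_A$ is locally injective, so its image contains infinitely
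many line points. By Prop.~\ref{PropFibers}, they cannot all have the same
image under~$F$ as~$j_A(w)$. This proves part~(2). \qed


\end{document}
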